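\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Pin}{\mathrm{Pin}}

\title{Limiting thresholds for pairs of solutions of random $K$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $x$-satisfiability threshold conjecture of Daud\'e, M\'ezard, Mora and Zecchina. For every $K\ge2$ and $0<x<1$, the property that a random $K$-SAT formula on $n$ variables has two solutions at distance $xn$ has a sharp threshold, at a clause density that does not depend on $n$.
\end{abstract}

\section{Introduction}

A random $K$-SAT formula passes abruptly from satisfiable to unsatisfiable as its clause density grows. Friedgut \cite{fr} proved this with a critical density that might depend on the number of variables. Ding, Sly and Sun \cite{dss} showed that the critical density converges when $K$ is large. Convergence for every $K$ was obtained very recently by Carenini \cite{ca}, and a second proof was given by OpenAI \cite{oa}; see also Panchenko \cite{pa}.

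The next question is how the solutions are arranged. M\'ezard, Mora and Zecchina \cite{mmz} call a formula {\em $x$-satisfiable} if it has two solutions that differ on a proportion $x+o(1)$ of the variables. They showed that for large $K$ there are densities at which this holds for small $x$ and for $x$ near $1/2$, but fails in between. This was early rigorous evidence for clustering, and such gaps are now a standard source of lower bounds for algorithms \cite{ga}. Daud\'e, M\'ezard, Mora and Zecchina \cite{dmmz} conjectured that for all $K\ge2$ and $0<x<1$, $x$-satisfiability has a sharp threshold at a constant density. They used the Friedgut--Bourgain criterion to prove a weaker statement, in which the constant is replaced by a sequence that is not known to converge.

In this paper we prove their conjecture (Theorem \ref{main}). The proofs of the satisfiability conjecture do not carry over, for two reasons. First, they compare formulas of different sizes by interpolation, as in \cite{bgt}, and this needs convexity. A random clause is violated by one of two assignments at distance $xn$ with probability about $2^{1-K}-2^{-K}(1-x)^K$, and the minus sign destroys the convexity. Second, they use the fact that if a shortened clause is likely to destroy all solutions, then many variables are frozen. That is false for pairs: if the two assignments must disagree everywhere, then every unit clause is fatal, although no variable need be frozen.

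We get around the first difficulty with a comparison that uses no convexity (Theorem \ref{conv}). We get around the second by fixing variables only to values on which the two assignments disagree (Theorem \ref{exact}).

\subsection{The random model}

The formula $F(n,m)$ has $n$ variables and $m$ independent clauses. Each clause has $K$ distinct uniformly chosen variables with uniform signs. We omit integer parts. An event holds {\em almost surely} (a.s.) if its probability tends to 1. A pair of assignments $(\sigma,\tau)$ {\em satisfies} a clause if both $\sigma$ and $\tau$ do, and {\em violates} it otherwise. Hamming distance is denoted by $d(\sigma,\tau)$.

\begin{theorem}\label{main}
For every $K\ge2$ there is a continuous function $\alpha_c:(0,1)\to(0,\infty)$ with the following property. For each $x\in(0,1)$ and each positive $\alpha\ne\alpha_c(x)$ there is $\gamma>0$ such that:
\begin{enumerate}
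\item[(a)] if $\alpha<\alpha_c(x)$, then a.s.\ every integer in $[(x-\gamma)n,(x+\gamma)n]$ is the distance between two solutions of $F(n,\alpha n)$;
\item[(b)] if $\alpha>\alpha_c(x)$, then a.s.\ no integer in that interval is such a distance.
\end{enumerate}
\end{theorem}

For a formula $F$ on $n$ variables, define
\[
\cost_x(F)=\min_{\sigma,\tau}\Big(\#\{\text{clauses violated by }(\sigma,\tau)\}+|d(\sigma,\tau)-xn|\Big),
\]
and put $e_n(\alpha,x)=\E\,\cost_x(F(n,\alpha n))/n$. Changing one clause changes the cost by at most 1.

\begin{theorem}\label{conv}
For all $K,\alpha,x$, the limit $e(\alpha,x)=\lim_n e_n(\alpha,x)$ exists.
\end{theorem}

\begin{theorem}\label{exact}
Suppose that $e(\alpha,x)=0$, and that $\alpha<1$ if $K=2$. Then for all $\alpha'<\alpha$ and $\gamma>0$, a.s.\ $F(n,\alpha'n)$ is satisfied by a pair with $|d(\sigma,\tau)-xn|\le\gamma n$.
\end{theorem}

\subsection{Tools}

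Suppose that a random variable $Y$ comes with a reference distribution, its {\em null law}. We write $D(Y\mid O)$ for the expected relative entropy, with respect to the null law, of the conditional law of $Y$ given $O$. We use the chain rule, Pinsker's inequality, and the identity $D(Y\mid O,Z)=D(Y\mid O)+I(Y;Z\mid O)$. We also use two results from \cite{blm}.

\begin{itemize}
\item {\em Marton's inequality.} Suppose that the null law of $Y=(Y_1,\dots,Y_m)$ is a product, and that changing one coordinate changes $f$ by at most 1. Then $\E f(Y)$ is within $\sqrt{mD(Y)/2}$ of the null mean of $f$.
\item {\em The modified logarithmic Sobolev inequality.} Let $T$ be a function of independent variables, and let $T_i$ be any function of all but the $i$th. With $\phi(y)=e^y-y-1$,
\begin{equation}\label{lsi}
\theta\,\E[Te^{\theta T}]-\E e^{\theta T}\log\E e^{\theta T}\le\sum_i\E\big[e^{\theta T}\phi(\theta(T_i-T))\big].
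\end{equation}
\end{itemize}

Let $\Lambda$ be the set of $2N$ literals on $N$ variables, and let $\lambda$ be the uniform distribution on $\Lambda^K$. Integrals, norms and densities refer to uniform probability measures unless we say otherwise. For a random density $a$ on $\Lambda^K$, put $J(a)=\E\int a\log a$.

Our first lemma says that a little extra information does not change a prediction. It is a form of the pinning lemma \cite{mo,ckpz}.

\begin{lemma}\label{pin}
Let $Y=(Y_1,\dots,Y_T)$ be elements of $\Lambda^K$ with null law $\lambda$, exchangeable given $O$. Let $a$ be the density of $Y_1$ given $O$. For any random variable $Z$, let $\hat a$ be the average over $t$ of the density of $Y_t$ given $(O,Z)$. Put
\[
\epsilon=D(Y_T\mid O,Y_{<T})-D(Y_1\mid O)+I(Y;Z\mid O)/T .
\]
Then $\E\|\hat a-a\|_1^2\le2\epsilon$. Moreover, $a'=\E[\hat a\mid Z]$ satisfies $\E\|\hat a-a'\|_1^2\le2(\epsilon+J(a)-J(a'))$.
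\end{lemma}

\begin{proof}
By exchangeability, $D(Y_t\mid O,Y_{<t})$ is nondecreasing in $t$. By convexity and the chain rule,
\[
TJ(\hat a)\le D(Y\mid O,Z)=D(Y\mid O)+I(Y;Z\mid O)\le T(J(a)+\epsilon).
\]
Both $a$ and $a'$ are conditional expectations of $\hat a$. So the expected relative entropies of $\hat a$ with respect to them are $J(\hat a)-J(a)$ and $J(\hat a)-J(a')$. Now apply Pinsker's inequality.
\end{proof}

A {\em step function with $C$ classes} is a function on $\Lambda^K$ that depends only on the classes of its arguments in some partition of $\Lambda$ into at most $C$ classes. Our second lemma is a regularity lemma in the spirit of \cite{fk,afks}. We need the approximation to depend continuously on the function.

\begin{lemma}\label{reg}
For each integer $t\ge1$ there is a map $u\mapsto u_t$ from the functions $\Lambda^K\to[0,1]$ to themselves with the following properties. All constants are independent of $N$.
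\begin{enumerate}
\item[(a)] For each $\xi>0$, $u_t$ is everywhere within $\xi$ of a step function with $C(t,\xi)$ classes.
\item[(b)] For all $u,u'$ we have $|u_t(z)-u'_t(z)|\le\sum_i f(z_i)$ for some $f$ with $\|f\|_2\le C(t)\|u-u'\|_2$.
\item[(c)] For each $\xi>0$ and each function $\mathcal C:\mathbb N\to\mathbb N$ there is $t_0$ such that every random $u$ has some $t\le t_0$ with $\E\sup_f|\int(u-u_t)f|\le\xi$. The supremum is over step functions with $\mathcal C(t)$ classes and $|f|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Singling out the $i$th argument turns $u$ into an operator $T_i:L^2(\Lambda^{K-1})\to L^2(\Lambda)$ of Hilbert--Schmidt norm at most 1. Put
\[
G=\frac1K\sum_iT_iT_i^*,\qquad \Pi=1-(1-G)^t,\qquad v_t=\Pi^{\otimes K}u .
\]
Let $u_t$ be $v_t$ truncated to $[0,1]$. Write $G_\ell,\Pi_\ell$ for the rows of these kernels at $\ell\in\Lambda$. Then $\Pi_\ell=\sum_{j<t}(1-G)^jG_\ell$, so $\|\Pi_\ell\|_2\le t$. Also
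\begin{equation}\label{feat}
v_t(z)=\langle u,\Pi_{z_1}\otimes\dots\otimes\Pi_{z_K}\rangle .
\end{equation}

Each $G_\ell$ is an average of images under the $T_i$ of vectors of norm at most 1. Each $T_i$ is within $\xi$, in operator norm, of an operator of rank at most $\xi^{-2}$. So the rows $G_\ell$ can be covered by boundedly many balls of any given radius. With (\ref{feat}), this gives (a), for $v_t$ as well as for $u_t$. Part (b) follows from (\ref{feat}) and $\|\Pi-\Pi'\|_{HS}\le t\|G-G'\|_{HS}\le2t\|u-u'\|_2$.

For (c), note that $\|T_i^*(1-\Pi)\|^2\le K\|G(1-G)^{2t}\|\le K/t$. Applying $\Pi$ to one argument at a time, we get
\begin{equation}\label{cut}
\Big|\int(u-v_t)f\Big|\le C^KK^2t^{-1/2}\|f\|_\infty
\end{equation}
for every step function $f$ with $C$ classes. The operators $\Pi^{\otimes K}$ are commuting positive contractions that increase with $t$. Hence $\|v_{t'}-v_t\|_2^2\le\|v_{t'}\|_2^2-\|v_t\|_2^2$ for $t'>t$.

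Fix $\xi_0=\xi/10$ and a rapidly increasing sequence of integers. Among its first $\xi_0^{-2}+2$ terms there are consecutive ones $t<t'$ with $\E\|v_{t'}-v_t\|_2^2\le\xi_0^2$. Let $f_0=v_t-u_t$. If the sequence grows fast enough, then (a) and (\ref{cut}) give $|\int(u-v_{t'})f|\le\xi_0^2$, both for $f=f_0$ and for every $f$ in (c). Since $0\le u\le1$,
\[
\|f_0\|_2^2\le\int(v_t-u)f_0\le\|v_{t'}-v_t\|_2\|f_0\|_2+\xi_0^2 .
\]
So $\|f_0\|_2\le\|v_{t'}-v_t\|_2+\xi_0$. Writing $u-u_t=(u-v_{t'})+(v_{t'}-v_t)+f_0$ gives (c).
\end{proof}

\section{Convergence of the cost}

Let $n,N\to\infty$ along any two sequences with $Q=\lfloor N/n\rfloor\to\infty$. We will show that $e_n\le e_N+o(1)$. Theorem \ref{conv} follows by taking $n$ along a sequence attaining the limsup, and $N$ along a much faster one attaining the liminf. All limits in this section are taken along a fixed nonprincipal ultrafilter.

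The plan is to take a formula on $N$ variables with an optimal pair, and to split the variables at random into $Q$ blocks. We then gradually replace the clauses by clauses that lie inside blocks. The pair stays almost as good, and the formula, viewed without the pair, stays almost uniformly random.

\subsection{The replacement process}

We regard clauses as elements of $\Lambda^K$. Allowing repeated variables changes $O(1)$ clauses in expectation, so it does not affect the limits. Let $M=\alpha N$, and let $A_1,\dots,A_M$ be independent with law $\lambda$. These are the {\em old} clauses. Let $s=(\sigma,\tau)$ be chosen uniformly among the pairs that attain their cost, and put $X=(s,A_1,\dots,A_M)$. Let $g$ be the indicator of the clauses that $s$ violates. It is a step function with four classes.

Independently of $X$, give each variable $v$ a uniform block $\beta(v)\in[Q]$. A literal belongs to the block of its variable. A.s.\ all but $o(Q)$ blocks have $(1+o(1))n$ variables, and these blocks contain all but $o(N)$ variables. Let $\nu$ be the law of $K$ independent uniform literals from a uniform nonempty block. Its one-dimensional marginals are within $o(1)$ of uniform in total variation. Old clauses have null law $\lambda$, and {\em new} clauses have null law $\nu$.

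At any time the current formula consists of $A_1,\dots,A_m$ and the new clauses made so far. Let $\omega$ be the list of the values $\beta(v)$ followed by those new clauses. We track
\[
\Phi=D(\text{current formula}\mid\beta),\qquad\Psi=D(\text{current formula}\mid\beta,s).
\]
Initially $\Phi=0$ and $\Psi\le N\log4$. The construction will treat $A_1,\dots,A_m$ symmetrically, so they remain exchangeable given $(s,\omega)$. Hence
\[
\kappa_k=D(A_{k+1}\mid s,\omega,A_{\le k})
\]
is nondecreasing in $k$. Put $\kappa(y)=\lim\kappa_{m-yN}$.

Fix a small $\eta>0$. Put $\eta^*=\eta\log(1/\eta)$, $\Gamma=\exp(\eta^{-2})$, $y_i=\eta^{i+1}$ and $i_0=\lceil2\eta^{-7}\rceil$. Implied constants depend only on $K$ and $\alpha$. As long as $m\ge2\eta N$, we perform a round of one of two kinds.

{\em Case 1: $\kappa(y_{i_0})>1/\eta$.} Delete the last $y_{i_0}N$ old clauses. Then $\Phi$ does not increase, and $\Psi$ falls by at least $1/\eta$ for each deleted clause.

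{\em Case 2: $\kappa(y_{i_0})\le1/\eta$.} There is $i<i_0$ with $\kappa(y_{i+1})-\kappa(y_i)<\eta^6$. Choose a continuity point $y\in(y_i/2,y_i)$ of $\kappa$. Put $k=m-yN$, $L=(y-y_{i+1})N$ and $R=(A_{\le k},\omega)$. Let $a$ be the density of $A_{k+1}$ given $(s,R)$. Then
\begin{equation}\label{flat}
J(a)=\kappa_k\le1/\eta+o(1),\qquad\kappa_{k+L}-\kappa_k\le\eta^6 .
\end{equation}
With $t$ as in Lemma \ref{test} below, define
\[
u=\frac{\min(a,\Gamma)}{\Gamma},\qquad b_1=\frac{(1-\eta)\Gamma u_t}{\max(1,\int\Gamma u_t)},\qquad b=b_1+1-\int b_1 .
\]
Thus $b$ is a density and $\eta\le b\le\Gamma+1$. Delete $A_{k+1},\dots,A_m$. Add new clauses $B_1,\dots,B_L$ which, given $(X,\omega)$, are independent with density $b/\int b\,d\nu$ with respect to $\nu$. We delete $(1+O(\eta))L$ clauses and add $L$.

Every round deletes at least $y_{i_0}N$ old clauses, so the number of rounds is bounded. At the end we delete the remaining old clauses.

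\begin{lemma}\label{test}
We can choose $t$, bounded in terms of $\eta$, so that $\E\int gb\le\E\int ga+O(\eta)$, and so that every conditional expectation $\bar b$ of $b$ satisfies
\[
\E\int a\log\bar b\ge J(\bar b)-O(\eta^*).
\]
\end{lemma}

\begin{proof}
Average several conditionally independent copies of $b$, and apply Lemma \ref{reg}(a) to each. This approximates $\log\bar b$, in expected $L^1$ norm and to any prescribed accuracy, by a bounded step function. The number of classes depends only on $t$, $\eta$ and the accuracy.

So by Lemma \ref{reg}(c) we may choose $t$ with
\[
\E\Big|\int\big(b_1-(1-\eta)\Gamma u\big)f\Big|\le\eta\qquad\text{for }f=1,\ g,\ \log\bar b .
\]
Here the normalisation in $b_1$ is controlled by testing $u-u_t$ against the constant function.

By (\ref{flat}), $\E\int(a-\Gamma u)\le(J(a)+1)/\log\Gamma=O(\eta)$. Hence the constant $b-b_1$ has mean $O(\eta)$, which gives the first claim. For the second, $a\ge(1-\eta)\Gamma u$ and $\log\bar b\ge\log\eta$, so
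\[
\E\int a\log\bar b\ge\E\int b_1\log\bar b-O(\eta^*).
\]
By Jensen's inequality $\int\log\bar b\le0$. So $\E\int b_1\log\bar b\ge\E\int b\log\bar b=J(\bar b)$.
\end{proof}

\subsection{The blocks cannot be told apart}

Fix a round of Case 2. To compare the old batch with the new one, we introduce an observer who sees part of each. Let $r_0=\eta L/\log(\Gamma+1)$. Choose $j\in[L]$ and $r\in[r_0]$ uniformly and independently of everything else. Draw {\em probes} $P_1,\dots,P_r$ independently from the density $b$ with respect to $\lambda$. The probes are used only in the analysis. Put
\[
O=(j,\,r,\,R,\,A_{k+1},\dots,A_{k+j-1},\,B_1,\dots,B_{L-j},\,P_1,\dots,P_r),\qquad\bar b=\E[b\mid O].
\]
All conditional laws in this subsection are also conditioned on $j,r$, and all estimates are averaged over them.

The main point of the proof is the following lemma.

\begin{lemma}\label{hom}
\begin{enumerate}
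\item[(a)] For $f=b$, $gb$ or $b\log b$, we have $\E|\int f\,d\nu-\int f|\to0$.
\item[(b)] $\E\int\bar b\log\bar b\,d\nu=J(\bar b)+o(1)$.
\end{enumerate}
\end{lemma}

A difference between $\nu$ and $\lambda$ would be witnessed by a colouring of the blocks, and such a colouring has entropy $o(N)$. The next lemma shows that a small perturbation makes the process independent of any such witness. The construction is Marton's sequential coupling \cite{ma}.

Let $\omega^*$ be the list $\omega$ followed by $B_1,\dots,B_{L-j},P_1,\dots,P_r$. Given a second list $\omega'$, primes denote objects computed from $(X,\omega')$ in place of $(X,\omega^*)$.

\begin{lemma}\label{couple}
Let $\Theta$ be any random variable with $H(\Theta)=o(N)$, jointly distributed with $(X,\omega^*)$. There is a random list $\omega'$ such that:
\begin{enumerate}
\item[(i)] the law of $\omega'$ given $(X,\Theta)$ is the law of $\omega^*$ given $X$;
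\item[(ii)] $\beta$ and $\beta'$ differ in $o(N)$ places in expectation, and $\E\|b-b'\|_1\to0$;
\item[(iii)] $I(X;\omega'\mid\omega^*)=o(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The list has $O(N)$ entries. Let $\mu_i$ be the law of $\omega^*_i$ given $(X,\omega^*_{<i})$, and let $\tilde\mu_i$ be its law given $(X,\Theta,\omega^*_{<i})$. Given $(X,\Theta)$, generate the pairs $(\omega_i^*,\omega'_i)$ in order, using the maximal coupling of $\tilde\mu_i$ and $\mu'_i$. This gives (i). Let $p_i$ be the conditional probability that the two entries differ. The expected relative entropies of $\tilde\mu_i$ with respect to $\mu_i$ sum to at most $H(\Theta)$. So by Pinsker's inequality, for every initial segment of the list,
\begin{equation}\label{tv}
\sum_i\E p_i\le o(N)+\sum_i\E\,d_{TV}(\mu_i,\mu_i').
\end{equation}

We first show that if $\sum\E p_i=o(N)$ on an initial segment, then (iii) holds for that segment. Each $\mu'_i$ has density at most $C=(\Gamma+1)/\eta$ with respect to a law $\mu^0_i$ determined by $\omega'_{<i}$: the uniform law on $[Q]$, or $\nu'$, or $\lambda$. Condition on $(X,\Theta,\omega^*,\omega'_{<i})$. Then $\omega'_i$ either equals $\omega^*_i$, or is drawn from a law with density at most $C/p_i$ with respect to $\mu_i^0$. Compare this rule with $(1-\xi)\delta_{\omega_i^*}+\xi\mu_i^0$, for a small $\xi>0$. By convexity, the expected relative entropy is at most
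\[
2\xi+\E\big[p_i\log(C/(\xi p_i))\big].
\]
The comparison rule does not involve $X$, so the sum of these terms bounds the mutual information. By concavity the sum is $O(\xi N)+o(N)$, and $\xi$ is arbitrary.

We now prove $\sum\E p_i=o(N)$ by induction over the rounds. For the entries $\beta(v)$ we have $\mu_i=\mu_i'$, so (\ref{tv}) applies. It follows that $\E\,d_{TV}(\nu,\nu')\to0$.

Suppose that the claim holds up to the start of some round of Case 2, and use the notation of that round. Apply Lemma \ref{pin} to $Y=(A_{k+1},\dots,A_{k+\xi N})$, conditioning on $(s,R)$ and taking $Z=(s,R')$. The mutual information in that lemma is $o(N)$ by the previous paragraph. So its $\epsilon$ is at most $\kappa(y-\xi)-\kappa(y)+o(1)$. By (i), $\E[\hat a\mid Z]$ is the primed density $a'$, and $J(a')=J(a)$. Since $\kappa$ is continuous at $y$, letting $\xi\to0$ gives $\E\|a-a'\|_1\to0$.

By Lemma \ref{reg}(b), $b-b'$ now tends to 0 in mean in $L^1(\lambda)$. It also does so in $L^1(\nu)$, since $\nu$ has nearly uniform marginals. Hence $\E\,d_{TV}(\mu_i,\mu'_i)\to0$ for the new clauses and probes of this round. By (\ref{tv}), the induction is complete.
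\end{proof}

\begin{proof}[Proof of Lemma \ref{hom}]
Consider a colouring of $[Q]$ in which colour $c$ has proportion $\pi_c$. For $z\in\Lambda^K$, put $\rho(z)=\pi_c^{1-K}$ if the blocks of $z_1,\dots,z_K$ all have colour $c$, and $\rho(z)=0$ otherwise. We make two observations.

First, let $f$ be bounded, and suppose that it can be approximated uniformly, to any accuracy, by step functions with a bounded number of classes. Then for every $\xi>0$ there is a colouring, with the number of colours and $\rho$ bounded, such that
\begin{equation}\label{colour}
\Big|\int f\,d\nu-\int f\rho\Big|\le\xi+o(1).
\end{equation}
Indeed, the average of a step function over the tuples from a set of literals is a Lipschitz function of the proportions of its classes in that set. So we colour each block by its rounded vector of proportions, and merge the very rare colours into the most common one. Any such colouring has entropy $O_{\xi,\eta}(Q)=o(N)$.

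Second, let $\Theta$ contain such a colouring and let $\omega'$ be given by Lemma \ref{couple}. Define $\rho'$ from the same colouring and $\beta'$. Then $\E\|\rho-\rho'\|_1\to0$. If $f'$ is a bounded function on $\Lambda^K$, computed from $(X,\omega')$ without using the names of the blocks, then
\begin{equation}\label{sym}
\E\Big[\int f'\rho'-\int f'\ \Big|\ X,\Theta\Big]\to0\quad\text{in mean}.
\end{equation}
This is because, by (i), the conditional law of $\omega'$ is invariant under renaming the blocks. Averaging over renamings replaces $\rho'(z)$ by $1+o(1)$ whenever $z$ meets $K$ distinct blocks. As $Q\to\infty$, almost all $z$ do.

For (a), let $\Theta$ consist of the colouring in (\ref{colour}) and the sign $\chi$ of $\int f\,d\nu-\int f$. By (ii) and (\ref{sym}),
\[
\E\Big|\int f\,d\nu-\int f\Big|\le\xi+\E\Big[\chi\Big(\int f'\rho'-\int f'\Big)\Big]+o(1)=\xi+o(1).
\]

For (b), by polynomial approximation on $[\eta,\Gamma+1]$ it is enough to show that $\E\int\bar b^{\,q}d\nu-\E\int\bar b^{\,q}\to0$ for each fixed integer $q$. Let $b^{(1)},\dots,b^{(q)}$ be conditionally independent copies of $b$ given $O$. Let $\Theta$ be the colouring in (\ref{colour}) for their product. Then
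\[
\E\int\bar b^{\,q}d\nu=\E\int\prod_ib^{(i)}d\nu=\E\int\rho\prod_ib^{(i)}\pm(\xi+o(1)).
\]

We apply Lemma \ref{pin} twice, conditioning on $O$ and taking $Y$ to be $T=\xi'N$ further probes. The relative entropy of a probe given the earlier ones is nondecreasing and at most $\log(\Gamma+1)$. Since $r$ is uniform in $[r_0]$,
\[
D(Y_T\mid O,Y_{<T})-D(Y_1\mid O)\le T\log(\Gamma+1)/r_0 .
\]
This tends to 0 with $\xi'$.

In the first application, draw $Y$ from $b^{(i)}$, and let $Z$ consist of $\Theta$ and the other copies. Then $I(Y;Z\mid O)\le H(\Theta)=o(N)$. Hence $\E[b^{(i)}\mid O,Z]$ is within $o(1)$ of $\bar b$ in expected $L^1$ norm. Replacing the copies one at a time, we obtain
\[
\E\int\rho\prod_ib^{(i)}=\E\int\rho\,\bar b^{\,q}+o(1).
\]

In the second application, construct $\omega'$ from $\Theta$, draw $Y$ from $b$, and take $Z=O'$. By (iii), $I(Y;O'\mid O)=o(N)$. By (ii), $\E[b\mid O']$ is within $o(1)$ of $\bar b'=\E[b'\mid O']$, and by (i), $J(\bar b')=J(\bar b)$. So the two bounds of Lemma \ref{pin} give $\E\|\bar b-\bar b'\|_1\to0$. Therefore, using (\ref{sym}),
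\[
\E\int\rho\,\bar b^{\,q}=\E\int\rho'(\bar b')^{q}+o(1)=\E\int\bar b^{\,q}+o(1).
\]
Since $\xi$ is arbitrary, (b) follows.
\end{proof}

\subsection{Proof of Theorem \ref{conv}}

We first show that a round of Case 2 increases $\Phi$ by at most $O(\eta^*)L$. By the chain rule, it is enough to prove
\begin{equation}\label{batch}
D(B_1,\dots,B_L\mid R)\le D(A_{k+1},\dots,A_{k+L}\mid R)+O(\eta^*)L .
\end{equation}
Conditioning on the probes can only increase the left side. It increases the relative entropy on the right by at most $r_0\log(\Gamma+1)=\eta L$. Now exchange old clauses for new ones one at a time. Since $j$ is uniform, the resulting telescoping sum reduces (\ref{batch}) to
\begin{equation}\label{one}
D(B_{L-j+1}\mid O)\le D(A_{k+j}\mid O)+O(\eta^*).
\end{equation}

By both parts of Lemma \ref{hom}, the left side of (\ref{one}) is $J(\bar b)+o(1)$. Since $\bar b$ is a density determined by $O$, we have $D(A_{k+j}\mid O)\ge\E\log\bar b(A_{k+j})$. The new batch and the probes are independent of the old batch given $(s,R)$. So by (\ref{flat}) and Pinsker's inequality, the density of $A_{k+j}$ given $(s,O)$ is within $2\eta^3$ of $a$ in expected $L^1$ norm. As $|\log\bar b|\le2\eta^{-2}$, Lemma \ref{test} gives
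\[
\E\log\bar b(A_{k+j})\ge\E\int a\log\bar b-O(\eta)\ge J(\bar b)-O(\eta^*).
\]
This proves (\ref{one}).

Next consider $\Psi$. Deleting the old clauses in a round of Case 2 lowers it by at least $LJ(a)$. Adding the new ones raises it by $L(J(b)+o(1))$, by Lemma \ref{hom}(a). Lemma \ref{test} with $\bar b=b$ gives $J(b)\le\E\int a\log b+O(\eta^*)\le J(a)+1$. So these rounds raise $\Psi$ by $O(N)$ in total. Since $\Psi\ge0$, the rounds of Case 1 delete only $O(\eta N)$ clauses. The final formula therefore has $M-O(\eta N)$ clauses, all new, and $\Phi=O(\eta^*N)$.

In a round of Case 2, each old clause is violated by $s$ with probability $\E\int ga$. By Lemmas \ref{hom}(a) and \ref{test}, each new clause is violated with probability at most $\E\int ga+O(\eta)$. So the expected number of violated clauses rises by $O(\eta N)$ over the whole process. Also $\beta$ is independent of $s$. So the numbers of disagreements of $s$ in the blocks deviate from their proportional shares by $o(N)$ in total, in expectation.

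Let $f$ be the sum, over the blocks, of $\cost_x$ of the final formula on that block. Restricting $s$ to each block gives
\[
\E f\le N(e_N+O(\eta)).
\]
Under the null law, almost every block carries a uniformly random formula with $(1+o(1))n$ variables and $(\alpha-O(\eta))n$ clauses. So the null mean of $f$ is at least $N(e_n-O(\eta))$. By Marton's inequality, applied given $\beta$, the two means differ by $O(N\sqrt{\eta^*})$. Letting $\eta\to0$ gives $e_n\le e_N+o(1)$. \qed

\section{From near-solutions to solutions}

\noindent{\bf Proof of Theorem \ref{exact}.} By Markov's inequality, a.s.\ some pair violates $o(n)$ clauses of $F(n,\alpha n)$ and has distance $xn+o(n)$.

We begin with $K=2$. As $\alpha<1$, the formula a.s.\ has a solution $\sigma^*$ \cite{cr,go}. From each clause violated by $\sigma$, choose a literal that is true in $\sigma^*$. Let $W$ be the closure of these literals in the implication digraph. All literals of $W$ are true in $\sigma^*$. Changing $\sigma$ to make them true gives a solution, because a clause containing the negation of a literal of $W$ has its other literal in $W$.

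The expected number of directed paths of length $\ell$ on distinct variables is at most $2n\alpha^\ell$. Every literal of $W$ either ends such a path, or is within distance $\ell$ of one of the $o(n)$ chosen literals. Balls of radius $\ell$ have sizes with bounded second moments, so there are $o(n)$ literals of the second kind. Letting $\ell\to\infty$ shows that a.s.\ $|W|=o(n)$. We repair $\tau$ in the same way. This settles the case $K=2$.

Now let $K\ge3$. We will prove an exponential tail bound for a hitting time. The replacement of a fixed variable by shorter random constraints goes back to \cite{fr}; see also \cite{hm}. Quantitative comparisons of short clauses with full ones, for a single assignment, were developed in \cite{ca,oa,oa2,pa}.

A {\em short constraint} is a uniformly random $(K-1)$-clause imposed on just one of $\sigma,\tau$, chosen uniformly. Let $U_1,\dots,U_G$ be independent short constraints, where $\Pr(G=i)=2^{-i-1}$ for $i\ge0$. Let $C_1,C_2,\dots$ be independent random clauses. Put $\epsilon=\gamma/\alpha$. For $w\le\gamma n$, let $S_t$ be the set of pairs that satisfy $U_1,\dots,U_G,C_1,\dots,C_t$ and have
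\[
|d(\sigma,\tau)-xn|\le w-\epsilon t .
\]
Let $T=\min\{t:S_t=\emptyset\}$, so that $T\le M:=\alpha n+1$. Fix $0<\theta\le1$ and put $Z=\E e^{\theta T}$.

A constraint {\em kills} a set if the set is nonempty and none of its members satisfies the constraint. For an independent random constraint $W$, define
\[
\pi(W)=\sum_{t\ge0}e^{\theta t}\Pr(W\text{ kills }S_t).
\]
Let $h_t$ be the conditional probability, given $S_t$, that a random clause kills $S_t$. Let $U$ be a fresh short constraint. Constants below may depend on $K,\alpha,\gamma$, but not on $n,w,\theta$.

\begin{lemma}\label{key}
We have $\pi(U)=O(Z)$ and $\sum_te^{\theta t}\,\E h_t^{2/3}=O(Z)$.
\end{lemma}

We prove the lemma after finishing the proof of the theorem. Take $w=\gamma n$, and apply (\ref{lsi}) to the $M$ clauses and one further variable, the list $(U_1,\dots,U_G)$.

Let $T_i$ be the value of $T$ when $C_i$ is ignored. Then $T_i\ge T$, and $T_i>T$ implies $T\ge i$. We have
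\begin{align*}
e^{\theta T}\phi(\theta(T_i-T))&\le e^{\theta T_i}\min\big(1,\theta^2(T_i-T)^2\big)\\
&\le2e^2\theta^2\sum_{i\le t\le t'<t+1/\theta}e^{\theta t}\,{\bf1}[T\le t,\ T_i>t'].
\end{align*}
The last step follows by counting the pairs $t\le t'$ among the last $\min(T_i-T,\lceil1/\theta\rceil)$ times before $T_i$.

Let $h$ be the probability that a random clause kills the set at time $t$, with $C_i$ ignored. The event in the last sum requires that $C_i$ kills this set and that $C_{t+1},\dots,C_{t'}$ do not. Its conditional probability is at most $h(1-h)^{t'-t}$. Summing over $t'$ gives at most $\min(1,2h/\theta)\le(2h/\theta)^{2/3}$. The set in question is distributed as $S_{t-1}$ with $w-\epsilon$ in place of $w$, and lowering $w$ can only lower $Z$. So by Lemma \ref{key}, each clause contributes $O(\theta^{4/3}Z)$ to (\ref{lsi}).

Let $T_0$ be the value of $T$ when the short constraints are ignored. Since $\Pr(G>i)=\Pr(G=i)$, adding them one at a time shows that $\sum_te^{\theta t}\Pr(T\le t<T_0)=\pi(U)$. So their contribution to (\ref{lsi}) is at most
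\[
\E[e^{\theta T_0}-e^{\theta T}]=(e^\theta-1)\pi(U)=O(\theta Z).
\]
It is also at most $\theta^2M^2\E e^{\theta T_0}\le2\theta^2M^2Z$. A weighted geometric mean of these two bounds is $O(\theta^{4/3}M^{2/3}Z)$.

Dividing (\ref{lsi}) by $\theta^2Z$ now gives $\frac{d}{d\theta}(\theta^{-1}\log Z)=O(n\theta^{-2/3})$. Integrating,
\begin{equation}\label{mgf}
\log\E e^{\theta(T-\E T)}=O(n\theta^{4/3})\qquad(0<\theta\le1).
\end{equation}
Thus for every $\xi>0$ there is $c>0$ with $\Pr(T\ge\E T+\xi n)\le e^{-cn}$. It follows that $\E|T-\E T|=2\E(T-\E T)_+=o(n)$.

Fix $\alpha'<\alpha_1<\alpha$. Take a pair of cost $o(n)$ for $F(n,\alpha n)$, and put the clauses in random order. With probability $e^{-o(n)}$, the pair violates none of the first $\alpha_1n$ clauses. Also $G=0$ with probability $1/2$, and $w-\epsilon\alpha_1n$ is of order $n$. Hence $\Pr(T>\alpha_1n)\ge e^{-o(n)}$. The tail bound forces $\E T\ge\alpha_1n-o(n)$. So a.s.\ $T>\alpha'n$, which proves the theorem. \qed

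\begin{proof}[Proof of Lemma \ref{key}]
Put $p_t=\Pr(T>t)$. Since $\E h_t\le p_t-p_{t+1}$, we have
\begin{equation}\label{haz}
\sum_te^{\theta t}\,\E h_t\le Z .
\end{equation}
Let $U^j$ be the conjunction of $j$ fresh short constraints. The law of $G+i$ is at most $2^i$ times the law of $G$. So adding them one at a time gives $\pi(U^j)\le2^j\pi(U)$.

Let $\Pin$ be the constraint that chooses two distinct random variables $v_1,v_2$, and fixes each $(\sigma_{v_i},\tau_{v_i})$ to an independent uniform element of $\{(0,1),(1,0)\}$. We claim that
\begin{equation}\label{up}
\pi(\Pin)=O(Z+\pi(U)).
\end{equation}

Consider first the event that $S_t\ne\emptyset$ and either some $U_i$ involves $v_1$ or $v_2$, or one of $C_1,\dots,C_t$ involves both. Its probability is $O(p_t/n)$; here we use that $\Pr(S_t\neq\emptyset\mid G)$ is nonincreasing in $G$. These events contribute $O(Z)$ to $\pi(\Pin)$.

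Outside that event, suppose that exactly $j$ of $C_1,\dots,C_t$ involve $v_1$ or $v_2$. Under $\Pin$, each of these is satisfied by its pinned variable in exactly one of $\sigma,\tau$. What remains of it is an independent short constraint on the other variables. Suppose that $\Pin$ kills $S_t$. Then the other $t-j$ clauses and $U_1,\dots,U_G$ are satisfied by some pair whose distance is within $w-\epsilon t$ of $xn$. But they cannot be satisfied together with the $j$ short constraints by a pair whose distance is within $w-\epsilon t-2$ of $xn$. Otherwise, resetting $v_1,v_2$ would give a member of $S_t$ satisfying $\Pin$.

Put $c=\lceil2/\epsilon\rceil$. Each clause meets $\{v_1,v_2\}$ with probability at most $2K/n$. Conditioning a short constraint to avoid $v_1,v_2$ at most doubles its probabilities. Summing over the positions of the $j$ clauses, we bound the probability of the present case by
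\[
\sum_{j\le t}\frac{(4KM/n)^j}{j!}\Pr\big(S_{t-j}\ne\emptyset,\ \text{no member of }S_{t+c}\text{ satisfies }U^j\big).
\]
The probability in this sum equals $p_{t-j}-p_{t+c}+\Pr(U^j\text{ kills }S_{t+c})$. Multiplying it by $e^{\theta t}$ and summing over $t$ gives at most $(j+c)e^jZ+2^j\pi(U)$. The sum over $j$ converges, and (\ref{up}) follows.

Next we bound $\pi(U)$ in terms of $\pi(\Pin)$. Suppose that $S_t\neq\emptyset$. Let $f_1$ be the number of literals that are false in $\sigma$ for every $(\sigma,\tau)\in S_t$, and define $f_2$ in the same way for $\tau$. With $(\cdot)_i$ denoting falling factorials, $U$ kills $S_t$ with probability
\[
\frac12\sum_{i=1}^2\frac{(f_i)_{K-1}}{2^{K-1}(n)_{K-1}} .
\]
Fix $\xi>0$. If $f_i\le\xi n$, then the $i$th fraction is at most $\xi f_i/(2n)$, because $K\ge3$. If $f_i>\xi n$, then it is at most $4h_t/\xi$ for large $n$. The constraint $\Pin$ makes a uniformly random literal true in $\sigma$, and likewise in $\tau$. So it kills $S_t$ with probability at least $f_i/(2n)$. By (\ref{haz}),
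\[
\pi(U)\le\xi\,\pi(\Pin)+4Z/\xi .
\]
Taking $\xi$ small and using (\ref{up}), we find that $\pi(\Pin)$ and $\pi(U)$ are both $O(Z)$.

Finally, let $\rho_t$ be the probability that a random 2-clause, imposed on both assignments, kills $S_t$. Such a clause is satisfied if its first literal is true only in $\sigma$ and its second is true only in $\tau$. This requirement is distributed as $\Pin$. Hence $\sum_te^{\theta t}\E\rho_t\le\pi(\Pin)=O(Z)$.

Join two literals by an edge if their disjunction kills $S_t$. Any three literals of a killing $K$-clause form a triangle in this graph. A graph with $m$ edges has at most $(2m)^{3/2}/6$ triangles. So $h_t=O(\rho_t^{3/2})$, and the lemma follows.
\end{proof}

\section{The threshold}

\noindent{\bf Proof of Theorem \ref{main}.} The function $e(\alpha,x)$ is nondecreasing in $\alpha$. Define
\[
\alpha^*(x)=\sup\{\alpha:e(\alpha,x)=0\}.
\]
Let $\alpha_c=\alpha^*$ if $K\ge3$, and $\alpha_c=\min(1,\alpha^*)$ if $K=2$.

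If $\alpha<(1-x)/K$, then the formula is a.s.\ satisfiable, as we see by keeping two literals of each clause \cite{cr,go}. Moreover, more than $xn$ variables occur in no clause, and they can be flipped freely. So $\alpha_c(x)>0$. For large $\alpha$, a Chernoff bound and a union bound show that a.s.\ every assignment violates at least $2^{-K-1}\alpha n$ clauses. So $\alpha_c(x)<\infty$.

Suppose that $\alpha>\alpha_c(x)$. If $K=2$ and $\alpha>1$, then a.s.\ there are no solutions \cite{cr,go}. Otherwise $e(\alpha,x)>0$, and by the bounded differences inequality the cost a.s.\ exceeds $e(\alpha,x)n/2$. This gives (b), with $\gamma=e(\alpha,x)/2$.

Suppose that $\alpha<\alpha_c(x)$. Choose $\alpha<\alpha'<\alpha_c(x)$, and put
\[
x_0=\min(x,1-x),\qquad\Delta=4K\alpha'/x_0,\qquad\gamma=x_0(1-\alpha/\alpha')^\Delta/10 .
\]
By Theorem \ref{exact}, a.s.\ $F(n,\alpha'n)$ is satisfied by a pair with $|d(\sigma,\tau)-xn|\le\gamma n$. At most $x_0n/4$ variables occur in more than $\Delta$ clauses. Among the other variables, $\sigma$ and $\tau$ agree on at least $x_0n/4$ and disagree on at least $x_0n/4$.

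Keep a uniformly random set of $\alpha n$ of the clauses; this gives $F(n,\alpha n)$. Each of those variables loses all its clauses with probability at least $(1-\alpha/\alpha')^\Delta-o(1)$. By Chebyshev's inequality, a.s.\ at least $2\gamma n$ variables of each kind do so. Flipping such variables in $\tau$, one at a time, realises every distance in the required interval. This gives (a).

Finally, (a) implies $\alpha_c(x')\ge\alpha$ whenever $|x'-x|<\gamma$, and (b) implies $\alpha_c(x')\le\alpha$ whenever $|x'-x|<\gamma$. So $\alpha_c$ is continuous. \qed

\section{Future Directions}

Our proof gives no formula for $\alpha_c(x)$, and no rate of convergence. Both would be of interest, especially near the values of $x$ at which a gap in the set of distances first opens.

It is also natural to prescribe all the distances among three or more solutions. The proof of Theorem \ref{conv} applies to such tuples, since it uses only that each variable takes finitely many values. Lemma \ref{key} does not extend in the same way. With three assignments, a fixed variable can leave a shortened clause on two of them at once, and we do not know how to compare that with full clauses.

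\begin{thebibliography}{99}
\bibitem{afks} N. Alon, E. Fischer, M. Krivelevich and M. Szegedy, Efficient testing of large graphs, {\em Combinatorica} 20 (2000).
\bibitem{bgt} M. Bayati, D. Gamarnik and P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, {\em Ann. Probab.} 41 (2013).
\bibitem{blm} S. Boucheron, G. Lugosi and P. Massart, {\em Concentration Inequalities}, Oxford University Press, 2013.
\bibitem{ca} G. Carenini, A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture, ECCC TR26-229 (2026).
\bibitem{cr} V. Chv\'atal and B. Reed, Mick gets some (the odds are on his side), {\em Proc. FOCS} 1992.
\bibitem{ckpz} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a, Information-theoretic thresholds from the cavity method, {\em Adv. Math.} 333 (2018).
\bibitem{dmmz} H. Daud\'e, M. M\'ezard, T. Mora and R. Zecchina, Pairs of SAT-assignments in random Boolean formulae, {\em Theoret. Comput. Sci.} 393 (2008); arXiv:cond-mat/0506053.
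\bibitem{dss} J. Ding, A. Sly and N. Sun, Proof of the satisfiability conjecture for large $k$, {\em Ann. of Math.} 196 (2022).
\bibitem{fr} E. Friedgut, with an appendix by J. Bourgain, Sharp thresholds of graph properties, and the $k$-SAT problem, {\em J. Amer. Math. Soc.} 12 (1999).
\bibitem{fk} A. Frieze and R. Kannan, Quick approximation to matrices and applications, {\em Combinatorica} 19 (1999).
\bibitem{ga} D. Gamarnik, The overlap gap property: a topological barrier to optimizing over random structures, {\em Proc. Natl. Acad. Sci. USA} 118 (2021).
\bibitem{go} A. Goerdt, A threshold for unsatisfiability, {\em J. Comput. System Sci.} 53 (1996).
\bibitem{hm} H. Hatami and M. Molloy, Sharp thresholds for constraint satisfaction problems and homomorphisms, {\em Random Structures Algorithms} 33 (2008).
\bibitem{ma} K. Marton, Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration, {\em Ann. Probab.} 24 (1996).
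\bibitem{mmz} M. M\'ezard, T. Mora and R. Zecchina, Clustering of solutions in the random satisfiability problem, {\em Phys. Rev. Lett.} 94 (2005).
\bibitem{mo} A. Montanari, Estimating random variables from random sparse observations, {\em Eur. Trans. Telecomm.} 19 (2008).
\bibitem{oa} OpenAI, A limiting satisfiability threshold for every fixed clause size, preprint (2026).
\bibitem{oa2} OpenAI, Variance of the random $k$-SAT hitting time, preprint (2026).
\bibitem{pa} D. Panchenko, The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula, arXiv:2611.35973 (2026).
\end{thebibliography}

\end{document}
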